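\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Soficity of one-relator groups\\ and of $L^2$-independent amalgams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A group is sofic if it can be approximated by permutations of finite sets. We
prove that every one-relator group is sofic, which answers a question of
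N.~Brown. In fact all probability measure preserving actions of a countable
one-relator group have finite models. This stronger property is also inherited
by amalgams with a free group along an $L^2$-independent subgroup. In
particular, amalgams of two free groups and HNN extensions of a free group are
sofic whenever the edge group has rank two.

Altogether we obtain a class of sofic groups which is closed under subgroups,
direct limits, free products, extensions with amenable quotient, one-relator
products of locally indicable groups, and $L^2$-independent amalgams.
\end{abstract}

\section{Introduction}

Sofic groups were introduced by Gromov \cite{Gr} and named by Weiss \cite{We}.
Throughout, groups and permutations act on the right unless stated otherwise.

\begin{definition}
A group $G$ is \emph{sofic} if for every finite $K\subset G$ and every
$\delta>0$ there are a finite set $V\ne\emptyset$ and a map
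$\sigma\colon G\to\Sym(V)$ such that each of the conditions
\[
 v\sigma(g)\sigma(g')=v\sigma(gg')\quad(g,g'\in K),\qquad
 v\sigma(g)\ne v\quad(1\ne g\in K)
\]
holds for at least $(1-\delta)|V|$ points $v\in V$.
\end{definition}

N.~Brown asked whether all one-relator groups are sofic, compare \cite{Pe}.
The answer is positive for positive relators, since these groups are residually
solvable \cite{Bau}, and for groups with torsion, since these are residually
finite \cite{Wi}. Some families which are neither residually finite nor
residually solvable are treated in \cite{Ban,Ber}. To our knowledge the general
case has remained open. Low dimension alone does not help: there are non-sofic
groups with a finite two-dimensional classifying space \cite{O,LM}.

\begin{theorem}\label{main}
Every one-relator group is sofic.
\end{theorem}

By \cite{Gr,We,ES1,ES2} this has the following consequences.

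\begin{corollary}
Let $G$ be a countable one-relator group. Then $G$ is surjunctive and
hyperlinear, it satisfies L\"uck's determinant conjecture, and its group ring
over any skew field is stably finite.
\end{corollary}

One-relator groups are built by HNN extensions over free subgroups. The usual
permanence results for soficity \cite{CD,ES4,Pa} require amenable edge groups,
so they do not apply. We work instead with a property of all actions of a
group. It is a form of the notion studied by Elek and Lippner \cite{EL} and by
P\u{a}unescu \cite{Pa}.

\begin{definition}\label{defmodel}
Let $\Gamma$ be a countable group. A \emph{$\Gamma$-space} is a standard
probability space $(\Omega,\mu)$ with a measure preserving action of $\Gamma$,
not necessarily free. A \emph{colouring} is a measurable map $\kappa$ from
$\Omega$ to a finite set.

Let $K\subset\Gamma$ be finite and $\delta>0$. A \emph{$(K,\delta)$-model} of
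$(\Omega,\kappa)$ consists of a finite set $V\neq\emptyset$, a map
$\sigma\colon\Gamma\to\Sym(V)$ with $\sigma(1)=\id$, and a colouring $\lambda$
of $V$, such that a uniformly random $v\in V$ satisfies:
\begin{itemize}
\item[(M1)] With probability at least $1-\delta$, we have
$v\sigma(g)\sigma(g')=v\sigma(gg')$ for all $g,g'\in K$.
\item[(M2)] One can couple $v$ with a $\mu$-random $\omega\in\Omega$ so that,
with probability at least $1-\delta$, we have
$\lambda(v\sigma(g))=\kappa(\omega g)$ for all $g\in K$.
\end{itemize}
We call $\Gamma$ \emph{strongly sofic} if such models exist for all
$\Omega$, $\kappa$, $K$ and $\delta$.
\end{definition}

Strongly sofic groups are sofic (Lemma \ref{implies}).

For amalgams we use Schick's work on the Atiyah conjecture \cite{S1}. He
combines two mechanisms. The first, which goes back to Linnell \cite{Li}, is
that in an extension with infinite cyclic quotient one can invert a Laurent
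polynomial whose extreme coefficient is invertible. The second is that von
Neumann ranks pass to limits, so that they are integers if they are integers
for approximating quotients. Among one-relator groups this reaches the positive
ones with torsion-free abelianization.

We work with equations in groups instead of linear equations.
For a single relator we solve for its extreme letter along a finite chain of
infinite cyclic quotients, which resembles the first mechanism. For several relators a von Neumann rank takes the
place of the extreme letter, and here integrality is essential. The relevant
condition is due to Antol\'{\i}n and Jaikin-Zapirain \cite{AJ}.

\begin{definition}
Let $F$ be free with basis $x_1,\dots,x_d$, and let $C\le F$ have basis
$w_1,\dots,w_k$. Then $C$ is \emph{$L^2$-independent} in $F$ if the Fox matrix
$(\partial w_i/\partial x_j)\in M(k\times d,\Z F)$ has von Neumann rank $k$.
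\end{definition}

Jaikin-Zapirain proved that this holds if and only if $C$ is
\emph{compressed}, i.e.\ is contained in no subgroup of $F$ of smaller rank
\cite[Corollary 1.2]{J}. None of our proofs depends on this characterization.

Recall that a group is \emph{locally indicable} if each of its non-trivial
finitely generated subgroups maps onto $\Z$. Our general result is:

\begin{theorem}\label{class}
The class of strongly sofic groups contains the trivial group and has the
following properties.
\begin{enumerate}
\item\label{c1} It is closed under subgroups, countable direct limits, free
products, and extensions of a normal subgroup with amenable quotient.
\item\label{c2} Let $A$ and $B$ be strongly sofic and locally indicable, and
let $r\in A*B$ be cyclically reduced of length at least $2$. Then
$(A*B)/\ncl{r}$ is strongly sofic.
\item\label{c3} Let $A$ be strongly sofic, let $F$ be free of finite rank, and
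let $C\le F$ be $L^2$-independent. Then $A*_CF$ is strongly sofic for every
embedding of $C$ in $A$.
\end{enumerate}
\end{theorem}

Part \ref{c1} is essentially known, compare \cite{Bo,ES3,Pa}. The new
statements are \ref{c2} and \ref{c3}.

\begin{corollary}\label{amalg}
Let $F$ and $F'$ be free groups of finite rank and let $C\le F$ be
$L^2$-independent. This holds for every subgroup $C$ of rank two. Then $F'*_CF$
is strongly sofic for every embedding $C\to F'$. So is the HNN extension
$\langle F,t\mid tct^{-1}=\theta(c),\ c\in C\rangle$ for every embedding
$\theta\colon C\to F$.
\end{corollary}

\begin{example}
Let $u_1,u_2$ and $v_1,v_2$ be two pairs of non-commuting words in $a,b$. Then
the two-relator group
$\langle a,b,t\mid tu_1t^{-1}=v_1,\ tu_2t^{-1}=v_2\rangle$ is sofic.
\end{example}

Both new statements are proved by showing that the epimorphism from the free
product onto the group in question splits ``off a set of small measure''.
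Singling out an extreme letter of a relator is the classical method of Magnus,
Brodskii \cite{Br} and Howie \cite{Ho}. Our way of discarding a sparse random
set of relators is close to the method by which Poulin and Wr\'obel \cite{PW}
compute the cost of one-relator groups. For part \ref{c3} we use Kielak's
theorem on Novikov homology \cite{K}, whose proof rests on \cite{S1}, together
with Stallings folds \cite{St}.

\subsection*{Organization of the paper}
Section \ref{sec:limits} contains the elementary permanence properties. In
Section \ref{sec:split} we give a criterion for a quotient of a strongly sofic
group to be strongly sofic. We verify it for one-relator products in Section
\ref{sec:onerel} and for $L^2$-independent amalgams in Section \ref{sec:L2}.
Section \ref{sec:proofs} deduces the results stated above, and Section
\ref{sec:gen} describes what remains open.

\section{Models for limits and amenable extensions}\label{sec:limits}

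From now on all groups are countable.

\begin{lemma}\label{coind}
Let $H\le\Gamma$ and let $\Omega_0$ be an $H$-space. Then there are a
$\Gamma$-space $\Omega$ and a measure preserving $H$-equivariant map
$\Omega\to\Omega_0$.
\end{lemma}
\begin{proof}
Take the coinduced space
\[
\Omega=\{f\colon\Gamma\to\Omega_0\mid f(\gamma h)=f(\gamma)h
\text{ for }\gamma\in\Gamma,\ h\in H\}\cong\Omega_0^{\Gamma/H}
\]
with the product measure and the action $(fg)(\gamma)=f(g\gamma)$. The map is
$f\mapsto f(1)$.
\end{proof}

\begin{lemma}\label{implies}
A strongly sofic group $\Gamma$ is sofic.
\end{lemma}
\begin{proof}
Let $K\ni1$ be finite. The shift on $[0,1]^\Gamma$ is essentially free. Hence
there is a colouring such that, outside a set of measure $\delta$, we have
$\kappa(\omega g)\ne\kappa(\omega)$ for all $1\ne g\in K$. In a
$(K,\delta)$-model, (M2) shows that these $\sigma(g)$ fix at most $2\delta|V|$
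points.
\end{proof}

\begin{proposition}\label{perm}
The trivial group is strongly sofic, and part \ref{c1} of Theorem \ref{class}
holds.
\end{proposition}
\begin{proof}
For the trivial group, approximate the law of $\kappa$ by a law with rational
weights. The statement about subgroups follows from Lemma \ref{coind}. In the
remaining cases let $\Gamma$ be the new group, and fix $\Omega$, $\kappa$, a
finite set $K\ni 1$ and $\delta>0$.

\smallskip\noindent
Case 1: $\Gamma$ is the direct limit of strongly sofic groups $\Gamma_i$.\\
For large $i$ the elements $g\in KK$ have lifts $\tilde g\in\Gamma_i$ with
$\tilde g\tilde g'=\widetilde{gg'}$ for $g,g'\in K$. Let $\Gamma_i$ act on
$\Omega$ through $\Gamma$, take a $(\tilde K,\delta)$-model, and send $g\in KK$
to $\sigma(\tilde g)$.

\smallskip\noindent
Case 2: $H\lhd\Gamma$ is strongly sofic and $\Gamma/H$ is amenable.\\
Lifting a F{\o}lner set gives a finite set $\Phi\subset\Gamma$ which injects
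into $\Gamma/H$, such that $tKK\subset H\Phi$ for at least $(1-\delta/2)|\Phi|$
elements $t\in\Phi$. If $t\in\Phi$ and $tg\in H\Phi$, write $tg=h(t,g)\,t^g$
with $h(t,g)\in H$ and $t^g\in\Phi$. Let $K'$ be the set of all $h(t,g)$ with
$g\in KK$. Take a $(K',\delta/2)$-model $(V,\sigma,\lambda)$ of the $H$-space
$\Omega$ with the colouring $\omega\mapsto(\kappa(\omega t))_{t\in\Phi}$.

The partially defined map $(v,t)\mapsto(v\sigma(h(t,g)),t^g)$ on $V\times\Phi$
is injective. Extend it to a permutation $\sigma'(g)$, and give $(v,t)$ the
colour $\lambda(v)_t$. Then (M1) follows from $h(t,gg')=h(t,g)h(t^g,g')$. For
(M2), let $v$ be coupled with $\omega$, choose $t$ independently, and couple
$(v,t)$ with $\omega t$. With probability at least $1-\delta$ the colour of
$(v,t)\sigma'(g)$ is $\kappa(\omega h(t,g)t^g)=\kappa(\omega tg)$ for all
$g\in K$.

\smallskip\noindent
Case 3: $\Gamma=A*B$ with $A$ and $B$ strongly sofic.\\
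Let $W$ consist of $1$ and the terminal segments of the normal forms of the
elements of $K$. Put $\kappa'(\omega)=(\kappa(\omega w))_{w\in W}$. Let
$K_A\subset A$ and $K_B\subset B$ consist of $1$ and the syllables of the
elements of $K$. For small $\eta>0$ take a $(K_A,\eta)$-model and a
$(K_B,\eta)$-model of $(\Omega,\kappa')$.

After passing to disjoint unions of copies, the two models have the same size.
By (M2) we can identify their underlying sets with one set $V$ so that the two
colourings differ in at most $2\eta|V|$ points. Let $\lambda'$ be one of these
colourings, and define $\sigma$ on $A*B$ using normal forms.

Below, ``most'' means all but $O(\eta)|V|$, with a constant depending only on
$K$. Reducing a product of two elements of $K$ to normal form takes a bounded
number of multiplications of syllables. Since permutations preserve the
counting measure, the equations in (M1) hold for most $v$.

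If $s\in K_A\cup K_B$ and $w,sw\in W$, then
$\kappa'(\omega s)_w=\kappa'(\omega)_{sw}$. Hence
$\lambda'(v\sigma(s))_w=\lambda'(v)_{sw}$ for most $v$. Applying this to one
syllable after another gives $\lambda'(v\sigma(g))_1=\lambda'(v)_g$ for all
$g\in K$ and most $v$. Thus $\lambda(v)=\lambda'(v)_1$ satisfies (M2) if $\eta$
is small. Infinite free products are covered by Case 1.
\end{proof}

In particular, countable amenable groups and countable free groups are strongly
sofic.

\section{Epimorphisms which almost split}\label{sec:split}

\begin{definition}
Let $R$ be a finite subset of a group $\Gamma$, let $N=\ncl{R}$ and
$G=\Gamma/N$. We regard every $G$-space $\Omega$ as a $\Gamma$-space. A
\emph{lifting cocycle} on $\Omega$ is a measurable map
$c\colon\Omega\times\Gamma\to\Gamma$ with
\[
 c(\omega,\gamma\gamma')=c(\omega,\gamma)\,c(\omega\gamma,\gamma'),
 \qquad c(\omega,\gamma)\in\gamma N .
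\]
We say that $(\Gamma,R)$ \emph{almost splits} if for every $\eps>0$ there is a
$G$-space with a lifting cocycle such that
$\mu\{\omega\mid c(\omega,r)\ne1\}\le\eps$ for each $r\in R$.
\end{definition}

The cocycle identity says that $(\omega,x)\gamma=(\omega\gamma,
x\,c(\omega,\gamma))$ defines an action of $\Gamma$ on $\Omega\times\Gamma$.
Hence a lifting cocycle can be prescribed independently on the factors of a
free product, and on the elements of a basis of a free group.

\begin{proposition}\label{split}
If $\Gamma$ is strongly sofic and $(\Gamma,R)$ almost splits, then $G$ is
strongly sofic.
\end{proposition}
\begin{proof}
Let $(\Omega_0,\kappa_0)$ be a coloured $G$-space, let $K_0\subset G$ be finite
and symmetric with $1\in K_0$, and let $\eta>0$. Put $K=K_0K_0$. Fix a set
theoretic section $s\colon G\to\Gamma$ with $s(1)=1$.

The group $N$ acts trivially on every $G$-space. For a lifting cocycle $c$, the
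map $c(\omega,\cdot)$ is therefore a homomorphism on $N$, and
\[
 c(\omega,\gamma r\gamma^{-1})=
 c(\omega,\gamma)\,c(\omega\gamma,r)\,c(\omega,\gamma)^{-1}.
\]
Each of the finitely many elements $s(g)s(g')s(gg')^{-1}$ with $g,g'\in K$ is a
product of conjugates of elements of $R^{\pm1}$. So we can choose a $G$-space
$\Omega_1$ and a lifting cocycle which is trivial on all these elements outside
a set of measure $\eta$. Pull it back to $\Omega=\Omega_0\times\Omega_1$ and
put $c_g(\omega)=c(\omega,s(g))$. Outside a set of measure $\eta$ we then have
\begin{equation}\label{mult}
 c_g(\omega)\,c_{g'}(\omega g)=c_{gg'}(\omega)\qquad(g,g'\in K).
\end{equation}
Choose a finite set $L\subset\Gamma$ with $1\in L$ such that, outside another
set of measure $\eta$,
\begin{equation}\label{fin}
 c_{g'}(\omega g)\in L\qquad(g\in K,\ g'\in KK).
\end{equation}

Define a colouring $\kappa$ of $\Omega$ which records two things. The first is
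the $\kappa_0$-colour of the $\Omega_0$-coordinate. The second is, for each
$g\in KK$, the element $c_g(\omega)$ if it lies in $L$, and $1$ otherwise. Take
an $(L,\eta)$-model $(V,\sigma,\lambda)$ of the $\Gamma$-space
$(\Omega,\kappa)$. For $g\in KK$ define $f_g\colon V\to V$ by
$f_g(v)=v\sigma(\gamma)$, where $\gamma\in L$ is the entry for $g$ in the colour
$\lambda(v)$.

With probability at least $1-4\eta$, the coupled pair $(v,\omega)$ satisfies
\eqref{mult}, \eqref{fin} and the equations in (M1) and (M2). Consider such a
pair and let $g,g'\in K$. We have $\lambda(v)=\kappa(\omega)$, so
$f_g(v)=v\sigma(c_g(\omega))$. Since $c_g(\omega)$ acts on $\Omega$ as $g$ does,
\begin{equation}\label{col}
 \lambda(f_g(v))=\kappa(\omega g).
\end{equation}
Consequently $f_1(v)=v$ and
\[
 f_{g'}(f_g(v))=v\,\sigma(c_g(\omega))\,\sigma(c_{g'}(\omega g))
 =v\,\sigma(c_{gg'}(\omega))=f_{gg'}(v).
\]

Let $V_0$ be the set of those $v$ for which $f_1(v)=v$ and
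$f_{g'}(f_g(v))=f_{gg'}(v)$ for all $g,g'\in K$. Then
$|V_0|\ge(1-4\eta)|V|$. Taking $g'=g^{-1}$ shows that $f_g$ is injective on
$V_0$ for $g\in K$. Extend $f_g|_{V_0}$ to a permutation $\sigma'(g)$ of $V$,
and put $\sigma'(g)=\id$ for $g=1$ and for $g\notin K$.

If $g,g'\in K_0$ and both $v$ and $v\sigma'(g)$ lie in $V_0$, then
$v\sigma'(g)\sigma'(g')=v\sigma'(gg')$. Together with \eqref{col}, this shows
that $\sigma'$ and the first component of $\lambda$ form a
$(K_0,4\eta(|K_0|+1))$-model of $(\Omega_0,\kappa_0)$. As $\eta$ is arbitrary,
$G$ is strongly sofic.
\end{proof}

\section{One-relator products}\label{sec:onerel}

We need two classical facts. For free factors they are due to Weinbaum
\cite{Wb} and Brodskii \cite{Br}, respectively.

\begin{theorem}[{\cite[Corollary 3.4 and Theorem 4.2]{Ho}}]\label{howie}
Let $A$ and $B$ be locally indicable. Let $w=s_1\cdots s_\ell\in A*B$ be
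cyclically reduced, with syllables $s_j$ and $\ell\ge2$.
\begin{enumerate}
\item No proper non-empty subword $s_i\cdots s_j$ of $w$ is trivial in
$(A*B)/\ncl{w}$.
\item If $w$ is not a proper power, then $(A*B)/\ncl{w}$ is locally indicable.
\end{enumerate}
\end{theorem}

The next lemma provides the extreme term. It is important that the function $h$
is bounded below, so that it can be used for an induction. The price for this
is the exceptional set $Z$.

\begin{lemma}\label{height}
Let $Q$ be locally indicable and let $P\subset Q$ be finite and non-empty. There
is $p\in P$ with the following property. For every $\eps>0$ there are a
$Q$-space $\Omega$, a measurable set $Z\subset\Omega$ with $\mu(Z)\le\eps$, an
integer $M$ and a measurable function $h\colon\Omega\to\{0,\dots,M\}$ such that
\[
 h(\omega q)<h(\omega p)\qquad
 \text{for all }\omega\notin Z\text{ and }q\in P\setminus\{p\}.
\]
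\end{lemma}
\begin{proof}
We use induction on $|P|$. If $|P|=1$, take a point for $\Omega$.

Otherwise fix $p_0\in P$. The subgroup $H$ generated by $p_0^{-1}P$ is
non-trivial, so there is an epimorphism $\varphi\colon H\to\Z$. The function
$q\mapsto\varphi(p_0^{-1}q)$ on $P$ vanishes at $p_0$ but not everywhere. The
set $P'$ where it takes its maximum is therefore a proper subset of $P$. The
induction hypothesis for $P'$ gives an element $p\in P'$ and, for $\eps/2$,
data $\Omega',Z',M',h'$.

We have $\varphi(p^{-1}q)=0$ for $q\in P'$. There is an integer $L\ge1$ with
$-L\le\varphi(p^{-1}q)\le-1$ for $q\in P\setminus P'$. Choose $m\ge2L/\eps$ and
let $H$ act on $\Z/m$ by translation through $\varphi$. Lemma \ref{coind} gives
a $Q$-space $\Omega''$ and a uniformly distributed function
$k\colon\Omega''\to\{0,\dots,m-1\}$ with
\[
 k(\xi g)\equiv k(\xi)+\varphi(g)\pmod m\qquad(\xi\in\Omega'',\ g\in H).
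\]
Pull everything back to $\Omega=\Omega'\times\Omega''$ and set
\[
 h=(M'+1)\,k+h',\qquad Z=Z'\cup\{\omega\mid k(\omega p)<L\}.
\]
Then $\mu(Z)\le\eps$. For $\omega\notin Z$ we have
$k(\omega q)=k(\omega p)+\varphi(p^{-1}q)$ as integers. If $q\notin P'$, then
$k(\omega q)\le k(\omega p)-1$, and hence $h(\omega q)<h(\omega p)$. If
$q\in P'\setminus\{p\}$, then $k(\omega q)=k(\omega p)$ and
$h'(\omega q)<h'(\omega p)$.
\end{proof}

\begin{proposition}\label{onerel}
Let $A$ and $B$ be locally indicable, and let $r\in\Gamma=A*B$ be cyclically
reduced of length at least $2$. Then $(\Gamma,\{r\})$ almost splits.
\end{proposition}
\begin{proof}
Write $r=u^n$ with $n\ge1$, where $u=s_1\cdots s_\ell$ is cyclically reduced and
not a proper power. The length $\ell$ is even. Exchanging $A$ and $B$ if
necessary, we assume that $s_j\in B$ for odd $j$ and $s_j\in A$ for even $j$.
Put $N=\ncl r$, $G=\Gamma/N$ and $Q=\Gamma/\ncl u$.

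By Theorem \ref{howie} the group $Q$ is locally indicable, the prefixes
$p_j=s_1\cdots s_j$ with $0\le j<\ell$ have distinct images in $Q$, and $u$ has
order $n$ in $G$. Apply Lemma \ref{height} to the images of the $p_j$. This
singles out one prefix $p=p_{j_0}$ and gives a $Q$-space $\Omega_1$ with a
function $h$ and a set $Z$ of measure at most $\eps$.

Let $\Omega_2$ be the $G$-space obtained by Lemma \ref{coind} from the action of
$\langle u\rangle\cong\Z/n$ on itself. On the $G$-space
$\Omega=\Omega_1\times\Omega_2$ we now have:
\begin{itemize}
\item a measurable set $D$ such that $\Omega$ is the disjoint union of
$D,Du,\dots,Du^{n-1}$;
\item the pullbacks of $h$ and $Z$. Since $u$ acts trivially on $\Omega_1$, they
satisfy $Zu=Z$ and $h(\omega u^ip_j)=h(\omega p_j)$.
\end{itemize}

Every measurable map $\tau\colon\Omega\to N$ defines a lifting cocycle by
\[
 c(\omega,a)=a\quad(a\in A),\qquad
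 c(\omega,b)=\tau(\omega)\,b\,\tau(\omega b)^{-1}\quad(b\in B).
\]
For this cocycle,
\begin{align*}
 c(\omega,u)&=\tau(\omega p_0)\,s_1\,\tau(\omega p_1)^{-1}s_2\,
 \tau(\omega p_2)\,s_3\cdots\tau(\omega p_{\ell-1})^{-1}s_\ell,\\
 c(\omega,r)&=c(\omega,u)\,c(\omega u,u)\cdots c(\omega u^{n-1},u).
\end{align*}
So $c(\omega,r)$ arises from the word $r$ by inserting exactly one factor
$\tau(\omega u^ip_j)^{\pm1}$ for each pair $(i,j)$ with $0\le i<n$ and
$0\le j<\ell$.

We now construct $\tau$. Put $\tau=1$ outside $(D\setminus Z)p$. For
$\omega\in D\setminus Z$ we define $\tau(\omega p)$ by induction on
$h(\omega p)$, as the solution of the equation $c(\omega,r)=1$. To see that this
makes sense, consider the factors with $(i,j)\ne(0,j_0)$.
\begin{itemize}
\item If $j=j_0$ and $i\ne0$, then $\omega u^ip\notin Dp$, so $\tau$ equals $1$
at this point.
\item If $j\ne j_0$, then $h(\omega u^ip_j)=h(\omega p_j)<h(\omega p)$, so
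$\tau$ is already defined at this point.
\end{itemize}
The equation therefore has the form $x\,\tau(\omega p)^{\pm1}y=1$ with known
$x,y\in\Gamma$. We have $xy\in N$, because $r$ and the known values of $\tau$
lie in $N$. Hence the unique solution lies in $N$. The induction has finitely
many steps and each step is measurable.

We obtain $c(\omega,r)=1$ for $\omega\in D\setminus Z$. Since $u^iru^{-i}=r$,
the element $c(\omega u^i,r)$ is conjugate to $c(\omega,r)$. It follows that
$c(\omega,r)=1$ for all $\omega\notin Z$.
\end{proof}

\section{$L^2$-independent subgroups}\label{sec:L2}

Let $F$ be free with basis $X=\{x_1,\dots,x_d\}$, where $d\ge1$, and let
$F=F_1\supset F_2\supset\cdots$ be its lower central series. We write $\rk_G$
for the von Neumann rank of matrices over $\Q G$. We use the following facts
from \cite[Sections 2 and 3]{S1}, which are based on \cite{Li} and on the
approximation theorem of \cite{S2}.

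\begin{theorem}\label{schick}
Let $J$ be a matrix over $\Q F$, and let $J_n$ be its image over $\Q[F/F_n]$.
\begin{enumerate}
\item $\rk_{F/F_n}J_n$ is the rank of $J_n$ over the Ore skew field of fractions
of $\Q[F/F_n]$.
\item $\rk_FJ=\lim_n\rk_{F/F_n}J_n$. Since the terms are integers, the sequence
is eventually equal to $\rk_FJ$.
\item The division closure $DF$ of $\Q F$ in the algebra of operators affiliated
to the von Neumann algebra of $F$ is a skew field, and $\rk_FJ$ is the rank of
$J$ over $DF$.
\end{enumerate}
\end{theorem}

The next lemma also follows from \cite{J}. We derive it directly from Theorem
\ref{schick}.

\begin{lemma}\label{ranktwo}
Every subgroup $C\le F$ of rank two is $L^2$-independent.
\end{lemma}
\begin{proof}
Let $a,b$ be a basis of $C$, and suppose that its Fox matrix $J$ has rank at
most $1$. For all large $n$ we have $a\notin F_n$, and $J_n$ has rank at most
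$1$ over the Ore field $D_n$ of $\Q[F/F_n]$.

Write $\bar g$ for the image of $g$ in $F/F_n$, and $\partial(g)\in D_n^d$ for
the image of its row of Fox derivatives. Then
\[
 \partial(gg')=\partial(g)+\bar g\,\partial(g'),\qquad
 \sum_j\partial(g)_j\,(\bar x_j-1)=\bar g-1 .
\]
The second formula gives $\partial(a)\ne0$. Hence $\partial(b)=z\,\partial(a)$
for some $z\in D_n$, and then $\bar b-1=z(\bar a-1)$.

Put $y=(\bar a-1)^{-1}\partial(a)$. The equation $\partial(g)=(\bar g-1)y$ holds
for $g=a,b$, and so for all $g\in C$. Thus $\partial$ vanishes on $C\cap F_n$.
By Magnus' theorem, $\partial(g)=0$ holds exactly for $g\in[F_n,F_n]$, compare
\cite{Fox}. Therefore $C\cap F_n\subset F_{n+1}$ for all large $n$. Since
$\bigcap_nF_n=1$, we get $C\cap F_n=1$ for large $n$. Then $C$ is nilpotent,
which is a contradiction.
\end{proof}

For a homomorphism $\varphi\colon H\to\Z$, the \emph{Novikov ring}
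$\widehat{\Q H}^\varphi$ consists of the formal sums $\sum_g a_gg$ which, for
each $t\in\Z$, have only finitely many non-zero terms with $\varphi(g)\le t$.

\begin{theorem}[{\cite[Theorem 5.2]{K}}]\label{kielak}
Let $J\colon(\Q F)^d\to(\Q F)^d$ be a map of left $\Q F$-modules which becomes
invertible over $DF$. Then there are a subgroup $H\le F$ of finite index and an
epimorphism $\varphi\colon H\to\Z$ such that
$\widehat{\Q H}^\varphi\otimes_{\Q H}J$ is surjective.
\end{theorem}

Kielak's theorem concerns chain complexes over finitely generated RFRS groups,
and it yields a non-empty open set of real characters of $H$ with vanishing
Novikov homology. We have specialized it to a complex with two terms over the
RFRS group $F$, chosen a non-zero rational character in that set, and rescaled
it.

Let $T$ be the Cayley tree of $F$, with an edge from $g$ to $gx$ for $g\in F$
and $x\in X$. The group $F$ acts on $T$ on the left. For $E\le F$, the graph
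$E\backslash T$ has the right $F$-set $E\backslash F$ as its vertex set. Each of
its oriented edges carries a letter from $X^{\pm1}$, and so does each oriented
edge of a graph which maps to it.

\begin{proposition}\label{label}
Let $C\le F$ be $L^2$-independent with basis $w_1,\dots,w_k$. Let $\Gamma$ be a
group containing $F$, let $N\lhd\Gamma$, let $a_i\in w_iN$ for $1\le i\le k$,
and let $\eps>0$. Then there are a subgroup $E\le F$ of finite index $n$ and
labels $\alpha(e)\in\Gamma$ on the oriented edges of $E\backslash T$ such that:
\begin{enumerate}
\item\label{l1} Reversing an edge inverts its label, and $\alpha(e)\in xN$ if
$e$ carries the letter $x$.
\item\label{l2} For all but at most $\eps n$ pairs $(v,i)$, the product of the
labels along the path which starts at the vertex $v$ and spells $w_i$ is $a_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Step 1: Choice of $E$.\\
The Fox rows of $w_1,\dots,w_k$ are linearly independent over the skew field
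$DF$, and the Fox rows of the $x_j$ are the standard basis vectors. Hence we can
choose $w_{k+1},\dots,w_d\in X$ so that the Fox matrix of $w_1,\dots,w_d$ is
invertible over $DF$. In particular every $x_j$ occurs in some $w_i$. The matrix
describes the map
\[
 J\colon(\Q F)^d\to C_1(T;\Q)\cong(\Q F)^d
\]
which sends the $i$-th basis vector to the path from $1$ to $w_i$. Its image is
spanned by the paths from $g$ to $gw_i$, where $g\in F$ and $1\le i\le d$.

Take $H$ and $\varphi$ from Theorem \ref{kielak}. Choose representatives of the
finitely many $H$-orbits of edges of $T$. If $e$ is a representative and
$g\in H$, assign the \emph{height} $\varphi(g)$ to the edge $ge$.

Each representative $e$ can be written as $Jy$, where $y$ has coefficients in
the Novikov ring. Let $y_0$ be the finite part of $y$ below a sufficiently large
value of $\varphi$. Then $e-Jy_0=J(y-y_0)$ is a finite combination of edges of
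positive height. Translating by $H$, we find an integer $L\ge1$ with the
following property:
\begin{quote}
Every edge of height $t$ is congruent, modulo the image of $J$, to a combination
of edges with heights in $\{t+1,\dots,t+L\}$.
\end{quote}
Let $m>L$, and let $S$ be the set of edges whose height lies in
$\{0,\dots,L-1\}$ modulo $m$. If $e\notin S$, then each edge in the combination
above lies in $S$ or has a larger residue in $\{L,\dots,m-1\}$ than $e$. By
descending induction on this residue,
\begin{equation}\label{span}
 C_1(T;\Q)=\operatorname{im}J+\Q S .
\end{equation}
Put $E=\varphi^{-1}(m\Z)$ and $n=[F:E]$. The graph $E\backslash T$ has $nd$
edges, and exactly $\beta=ndL/m$ of them lie in $E\backslash S$.

\smallskip\noindent
Step 2: A graph which folds onto $E\backslash T$.\\
We construct a finite graph $Y$ with a map to $E\backslash T$. Start with the
vertices of $E\backslash T$, which we call \emph{base vertices}. For each base
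vertex $v$ and each $1\le i\le d$, attach an arc from $v$ to $vw_i$, subdivided
so that it spells the reduced word $w_i$. Also attach a copy of each edge of
$E\backslash S$. The map $Y\to E\backslash T$ is onto, and
\[
 \chi(Y)=n-nd-\beta=\chi(E\backslash T)-\beta .
\]

Let $\hat Y$ be the pullback of $Y$ to $T$. By \eqref{span}, the boundary of
each edge of $T$, regarded as a difference of two base vertices of $\hat Y$, is
the boundary of a rational $1$-chain of $\hat Y$. So these two vertices lie in
one component, and $\hat Y$ is connected. Equivalently, $Y$ is connected and
$\pi_1Y\to E$ is onto.

By \cite{St}, the map $Y\to E\backslash T$ is a composition of finitely many
folds and an immersion. This immersion is onto and $\pi_1$-surjective, so it is
an isomorphism. A fold identifies two oriented edges $e_1\ne e_2$ with the same
initial vertex and the same image. Call it \emph{good} if their terminal
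vertices differ, and \emph{bad} otherwise. A good fold preserves the Euler
characteristic and a bad fold raises it by one. Hence there are exactly $\beta$
bad folds.

\smallskip\noindent
Step 3: Transport of labels.\\
Different arcs of $Y$ have no edges in common, and $a_i\in w_iN$. We can
therefore label $Y$ so that condition \ref{l1} holds and the product along the
arc $(v,i)$ is $a_i$ for all $v$ and all $i\le k$. We carry the labels, and the
images of these arcs, through the sequence of folds. At each stage, the base
vertices correspond bijectively to the vertices of $E\backslash T$.

Consider a good fold. The terminal vertices of $e_1$ and $e_2$ are distinct and
have the same image. So one of them, say the terminal vertex $z$ of $e_2$, is
not a base vertex. Put $\nu=\alpha(e_2)^{-1}\alpha(e_1)\in N$. Multiply the
label of every oriented edge ending in $z$ by $\nu$ on the right, and the label
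of every oriented edge starting in $z$ by $\nu^{-1}$ on the left. This preserves
condition \ref{l1} and all products along paths between base vertices.
Afterwards $e_1$ and $e_2$ have equal labels. This is also true if $z$ is their
common initial vertex, since both then acquire the same left factor. So the
labels descend to the folded graph.

At a bad fold we give the new edge the label of $e_1$. We discard all arcs whose
image in $E\backslash T$ crosses the image of $e_1$. The products along the
remaining arcs do not change.

Each occurrence of a letter in some $w_i$ has at most one lift to a given edge
of $E\backslash T$. Hence a bad fold discards at most $\sum_i|w_i|$ arcs. In
total we discard at most $(ndL/m)\sum_i|w_i|$ arcs. Since $L$ does not depend on
$m$, this is at most $\eps n$ for large $m$.
\end{proof}

\begin{proposition}\label{amsplit}
Let $C\le F$ be $L^2$-independent with basis $w_1,\dots,w_k$, and let
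$\psi\colon C\to A$ be an embedding in a group $A$. Put $\Gamma=A*F$ and
$R=\{w_i\psi(w_i)^{-1}\mid1\le i\le k\}$. Then $(\Gamma,R)$ almost splits.
\end{proposition}
\begin{proof}
Let $N=\ncl R$, so that $G=\Gamma/N=A*_CF$ contains $F$. Apply Proposition
\ref{label} with $a_i=\psi(w_i)$. By Lemma \ref{coind} there are a $G$-space
$\Omega$ and a uniformly distributed $F$-equivariant map
$v\colon\Omega\to E\backslash F$.

Define a lifting cocycle as follows. For $a\in A$ put $c(\omega,a)=a$. For
$x\in X$ let $c(\omega,x)$ be the label of the edge with letter $x$ which starts
at $v(\omega)$. Then $c(\omega,w_i)$ is the product of the labels along the path
from $v(\omega)$ which spells $w_i$. Outside a set of measure $\eps$ it equals
$\psi(w_i)$, and then $c(\omega,w_i\psi(w_i)^{-1})=1$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{class}]
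Part \ref{c1} is Proposition \ref{perm}. It shows that the free products $A*B$
and $A*F$ are strongly sofic. Parts \ref{c2} and \ref{c3} now follow from
Proposition \ref{split}, together with Propositions \ref{onerel} and
\ref{amsplit}, respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A one-relator group is the free product of a finitely generated one-relator
group and a free group. Soficity depends only on finitely generated subgroups,
so it suffices to show that countable one-relator groups are strongly sofic. Let
the relator $r$ be cyclically reduced.

If $r$ involves at most one generator, the group is a free product of cyclic
groups, and part \ref{c1} of Theorem \ref{class} applies. Otherwise let $A$ be
generated by one of the generators which occur in $r$, and let $B$ be generated
by all other generators. These free groups are locally indicable and strongly
sofic. A cyclic permutation of $r$ is cyclically reduced of length at least $2$
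in $A*B$, so part \ref{c2} applies. Lemma \ref{implies} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{amalg}]
The statement about rank two is Lemma \ref{ranktwo}, and the statement about
$F'*_CF$ is a case of part \ref{c3} of Theorem \ref{class}.

In the HNN extension put $F^{(i)}=t^iFt^{-i}$. The group
$G_{i,j}=\langle F^{(i)},\dots,F^{(j)}\rangle$ is the amalgam of $G_{i,j-1}$ and
$F^{(j)}$ along $t^jCt^{-j}$, which is $L^2$-independent in $F^{(j)}$. By
induction on $j-i$, all $G_{i,j}$ are strongly sofic. Their directed union is a
normal subgroup with quotient $\Z$. Now apply part \ref{c1}.
\end{proof}

\section{Generalizations}\label{sec:gen}

The operations of Theorem \ref{class} can be iterated. By Theorem \ref{howie}, a
one-relator product of locally indicable groups is again locally indicable if
the relator is not a proper power. It can then serve as a factor in the next
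application of part \ref{c2}.

Our proof needs the factors to be strongly sofic, even if one only wants to
conclude that the resulting group is sofic. The reason is that Proposition
\ref{split} uses models for the coinduced actions of Lemma \ref{coind}. We do
not know whether parts \ref{c2} and \ref{c3} remain true with ``sofic'' in place
of ``strongly sofic''.

The presentation complex of a torsion-free one-relator group has vanishing
second $L^2$-Betti number \cite{DL}, and $L^2$-independence is a relative form
of the same condition. This suggests the question whether the fundamental group
of every finite $2$-complex with vanishing second $L^2$-Betti number is sofic.
We do not prove this. The rank condition only allows one to solve the
linearized equations. We passed from these to equations in the group by the
subword theorem in Section \ref{sec:onerel} and by folding in Section
\ref{sec:L2}, and neither tool is available for a general presentation.

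\begin{thebibliography}{99}
\small

\bibitem{AJ} Y.~Antol\'{\i}n and A.~Jaikin-Zapirain, \emph{The Hanna Neumann
conjecture for surface groups}, Compos. Math. 158 (2022).

\bibitem{Ban} J.~Bannon, \emph{A non-residually solvable hyperlinear one-relator
group}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{Bau} G.~Baumslag, \emph{Positive one-relator groups}, Trans. Amer.
Math. Soc. 156 (1971).

\bibitem{Ber} F.~Berlai, \emph{A new family of sofic one-relator groups},
preprint (2025).

\bibitem{Bo} L.~Bowen, \emph{Periodicity and circle packings of the hyperbolic
plane}, Geom. Dedicata 102 (2003).

\bibitem{Br} S.~D.~Brodskii, \emph{Equations over groups, and groups with one
defining relation}, Sibirsk. Mat. Zh. 25 (1984).

\bibitem{CD} B.~Collins and K.~Dykema, \emph{Free products of sofic groups with
amalgamation over monotileably amenable groups}, M\"unster J. Math. 4 (2011).

\bibitem{DL} W.~Dicks and P.~Linnell, \emph{$L^2$-Betti numbers of one-relator
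groups}, Math. Ann. 337 (2007).

\bibitem{EL} G.~Elek and G.~Lippner, \emph{Sofic equivalence relations},
J. Funct. Anal. 258 (2010).

\bibitem{ES1} G.~Elek and E.~Szab\'o, \emph{Sofic groups and direct finiteness},
J. Algebra 280 (2004).

\bibitem{ES2} G.~Elek and E.~Szab\'o, \emph{Hyperlinearity, essentially free
actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).

\bibitem{ES3} G.~Elek and E.~Szab\'o, \emph{On sofic groups}, J. Group Theory 9
(2006).

\bibitem{ES4} G.~Elek and E.~Szab\'o, \emph{Sofic representations of amenable
groups}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{Fox} R.~H.~Fox, \emph{Free differential calculus. I}, Ann. of Math. 57
(1953).

\bibitem{Gr} M.~Gromov, \emph{Endomorphisms of symbolic algebraic varieties},
J. Eur. Math. Soc. 1 (1999).

\bibitem{Ho} J.~Howie, \emph{On locally indicable groups}, Math. Z. 180 (1982).

\bibitem{J} A.~Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid},
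arXiv:2403.09515.

\bibitem{K} D.~Kielak, \emph{Residually finite rationally solvable groups and
virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{LM} W.~Lee and A.~Miasnikov, \emph{Exotic torsion-free hyperbolic
groups from a new model of random groups I: Kaplansky's conjectures,
non-soficity and non-residual finiteness}, arXiv:2612.02155.

\bibitem{Li} P.~Linnell, \emph{Division rings and group von Neumann algebras},
Forum Math. 5 (1993).

\bibitem{O} OpenAI, \emph{A torsion-free group algebra that is not directly
finite}, preprint (2026), github.com/openai/math.

\bibitem{Pa} L.~P\u{a}unescu, \emph{On sofic actions and equivalence relations},
J. Funct. Anal. 261 (2011).

\bibitem{Pe} V.~Pestov, \emph{Hyperlinear and sofic groups: a brief guide},
Bull. Symbolic Logic 14 (2008).

\bibitem{PW} A.~Poulin and K.~Wr\'obel, preprint on the cost of locally
indicable one-relator groups (2025).

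\bibitem{S1} T.~Schick, \emph{Integrality of $L^2$-Betti numbers}, Math. Ann.
317 (2000); erratum, Math. Ann. 322 (2002). We refer to the corrected arXiv
version.

\bibitem{S2} T.~Schick, \emph{$L^2$-determinant class and approximation of
$L^2$-Betti numbers}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{St} J.~Stallings, \emph{Topology of finite graphs}, Invent. Math. 71
(1983).

\bibitem{Wb} C.~M.~Weinbaum, \emph{On relators and diagrams for groups with one
defining relation}, Illinois J. Math. 16 (1972).

\bibitem{We} B.~Weiss, \emph{Sofic groups and dynamical systems}, Sankhy\=a
Ser.~A 62 (2000).

\bibitem{Wi} D.~Wise, \emph{The structure of groups with a quasiconvex
hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press (2021).

\end{thebibliography}
\end{document}
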